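# The converse of Stallings' theorem for Murasugi sums in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozbagci and Popescu-Pampu proved that, in every dimension, a generalized Murasugi sum of pages of open books is again a page. We determine when the converse holds for sums along a ball. It holds in all dimensions at least 6, with no assumption on fundamental groups and for a much larger class of summing regions. It fails in dimension 5. In dimension 4 it holds topologically, and its smooth form is equivalent to the Schoenflies conjecture. In each of these dimensions we characterize the hypersurfaces that occur as summands of pages.

## 1. Introduction

Manifolds are smooth and need not be orientable. A *Seifert hypersurface* is a compact connected cooriented hypersurface $M$, with nonempty boundary, in a closed connected manifold $W$. We write $w=\dim W\ge 3$. We call $M$ a *page* if it is a page of an open book on $W$.

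Let $M_i\subset W_i$, $i=1,2$, be Seifert hypersurfaces with a common *patch* $P$ in the sense of [OP, §7]. Thus $P$ is a nonempty compact codimension-zero submanifold of both, and the attaching regions
$$A_i=P\cap N_i\subset\partial P,\qquad\text{where } N_i=\overline{M_i\setminus P},$$
are disjoint. Remove a thickening of $P$ on its positive side from $W_1$, remove one on its negative side from $W_2$, and glue the remainders. The result is the *sum* $M=M_1\cup_PM_2\subset W$.

If $P$ is a ball, then $W=W_1\#W_2$ and we call $M$ a *Murasugi sum*. This includes the operations considered in [St], [Ga] and [Li], and the four-dimensional Murasugi sum of [KKKMN].

### Previous results

- For $w=3$, Stallings [St] proved that a Murasugi sum of pages is a page. Gabai [Ga] proved the converse: if the sum is a page, so are both summands.
- Lines [Li] extended Stallings' theorem to plumbings of highly connected hypersurfaces in odd-dimensional spheres.
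- Ozbagci and Popescu-Pampu [OP, Theorem 9.3] proved that a sum of pages is a page, for every $w$ and every $P$. They do not prove a converse.
- Karimi, Kim, Kindred, Miller and Naylor recently studied Murasugi sums in $S^4$. They record the same implication there [KKKMN, Corollary 2.18].

See [Ki] for a recent survey. I know of no previous extension of Gabai's converse to $w\geq4$.

### New results

Cutting $W$ along $M$ gives a cobordism $X$, relative to the boundary, between two copies of $M$. The hypersurface $M$ is a page exactly when $X$ is a product. Call $M$ an *h-page* if $X$ is an h-cobordism, and an *s-page* if moreover its Whitehead torsion vanishes.

**Theorem A.** *Suppose that every loop in $P$ is null-homotopic in $M_1$. If the sum $M$ is an h-page, or an s-page, then so is $M_1$. If $w\ge6$ and $M$ is a page, then $M_1$ is a page. The same holds with $M_1$ and $M_2$ exchanged.*

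Together with [OP], this gives an equivalence.

**Corollary.** *Let $w\ge6$, and suppose that every loop in $P$ is null-homotopic in both summands, for example that $P$ is simply connected. Then $M$ is a page if and only if $M_1$ and $M_2$ are pages.*

No s-cobordism theorem is available in dimension 4, so there we use a geometric argument. Call a homotopy 4-sphere $\Sigma$ *invertible* if $\Sigma\setminus\operatorname{int}D^4$ embeds smoothly in $S^4$.

**Theorem B.** *Let $w=4$. A Seifert hypersurface $M_1\subset W_1$ is a Murasugi summand of a page if and only if $M_1\subset W_1\#\Sigma$ is a page for some invertible homotopy sphere $\Sigma$. Here the connected sum is taken away from $M_1$. Consequently:*

1. *If a Murasugi sum is a page, then both summands are pages of topological open books.*
2. *The statement "every Murasugi summand of a page is a page" is equivalent to the smooth Schoenflies conjecture, that every smooth $S^3\subset S^4$ bounds smooth 4-balls.*

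**Theorem C.** *Let $w=5$. The Murasugi summands of pages are exactly the s-pages. Some of these are not pages.*

Given Theorem A, Theorem C follows quickly from results of Quinn, Kreck and Donaldson. Related phenomena for connected sums of knots in $S^5$ were studied by Saeki [Sa].

Finally, the hypothesis on $P$ in Theorem A cannot be dropped.

**Theorem D.** *Let $w\geq4$, and let $P$ be a connected patch in a compact connected $(w-1)$-manifold $M_1$. Suppose that some orientation-preserving embedded loop in $P\cap\partial M_1$ is essential in $M_1$. Then there are a Seifert embedding $M_1\subset W_1$ which is not an h-page, and a page $M_2\subset W_2$, whose sum along $P$ is a page.*

In particular, suppose that $w\ge6$, that $M_1$ is orientable, and that $\pi_1P$ is normally generated by loops in $P\cap\partial M_1$. Then the hypothesis of Theorem A is necessary and sufficient for its conclusion to hold for all sums involving $(M_1,P)$.

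## 2. The splitting of a sum

Let $X_i$ be $W_i$ cut along $M_i$. It is connected, and its boundary is identified with $\partial(I_i\times M_i)$, where we take $I_1=[0,1]$ and $I_2=[-1,0]$. Write
$$j_i^\pm:M_i\to M_i^\pm\subset X_i$$
for the inclusions of the top and the bottom. Conversely, every compact connected manifold with such a boundary identification comes from a Seifert hypersurface [OP, Proposition 6.12].

Put
$$X_1^\sharp=X_1\cup_{I_1\times A_2}(I_1\times N_2),\qquad X_2^\sharp=X_2\cup_{I_2\times A_1}(I_2\times N_1).$$
Both are cobordisms from $M$ to $M$. By [OP, Definition 8.4 and Proposition 9.1], cutting $W$ along $M$ gives their composition
$$X=X_2^\sharp\cup_{0\times M}X_1^\sharp .$$

Put $J=[-1,1]$. Denote the copies of $M$ at levels $-1,0,1$ by $M^-,M^0,M^+$, and their inclusions into $X$ by $j^-,j^0,j^+$. Collapsing the product pieces gives two facts.

**(2.1)** The pairs $(X_1^\sharp,M^+)$, $(X_1^\sharp,M^0)$, $(X_2^\sharp,M^0)$, $(X_2^\sharp,M^-)$ have the same homology and torsion, with any local coefficients, as $(X_1,M_1^+)$, $(X_1,M_1^-)$, $(X_2,M_2^+)$, $(X_2,M_2^-)$ respectively.

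**(2.2)** The manifold $X$ deformation retracts to $X_1\cup_{0\times P}X_2$, and $j^0=j_1^-\cup j_2^+$.

The hypersurface $M$ is a page if and only if there is a diffeomorphism $X\to J\times M$ which is the identity on $M^+\cup (J\times\partial M)$. By uniqueness of collars, it suffices that $(X,M^+)\cong(J\times M,1\times M)$ after smoothing corners. We then say that the pair $(X,M^+)$ is a product.

## 3. Proof of Theorem A

Reversing all coorientations exchanges the roles of the summands, so it suffices to treat $M_1$. Assume that $j^-$ and $j^+$ are homotopy equivalences.

The middle level $M^0$ yields a degree-one self-map of $M$. Whether such maps must be homotopy equivalences is a form of a classical problem of Hopf. We avoid that problem by using free products. Below, the rank of a group is its minimal number of generators.

**Lemma 3.1.** *Let $\alpha:G\to\Gamma$ be an isomorphism, $C$ a free factor of $G$, and $B\le\Gamma$ a finitely generated subgroup. If $\alpha(C)\subset B$ and $\operatorname{rk}B\le\operatorname{rk}C$, then $\alpha(C)=B$.*

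*Proof.* By the Kurosh subgroup theorem, $B=\alpha(C)*B'$ for some $B'$. By Grushko's theorem rank is additive under free products, so $B'=1$. ∎

### Step 1: integral homology

There is a homotopy equivalence $r:X\to M$ with $rj^-=\mathrm{id}$ which is the projection on $J\times\partial M$. The map $f=rj^0$ is the identity on $\partial M$. It preserves $w_1(M)$, because $w_1(X)$ restricts to $w_1(M)$ under both $j^-$ and $j^0$.

Thus $f$ has a degree, defined with orientation coefficients. Restricting to the boundary shows that this degree is $\pm1$.

Such a map is onto on $\pi_1$, since it lifts to no nontrivial connected cover. It is onto on $H_*(M;\mathbb Z)$ by Poincaré–Lefschetz duality and the formula $f_*(f^*u\cap[M])=\pm u\cap[M]$. A surjective endomorphism of a finitely generated abelian group is an isomorphism. Hence

$$j^0\text{ is onto on }\pi_1\text{ and an isomorphism on integral homology.}\tag{3.1}$$

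Now $H_*(X,M^0)=H_*(X_1^\sharp,M^0)\oplus H_*(X_2^\sharp,M^0)$, so both summands vanish. Therefore $X_2^\sharp\to X$ is a homology isomorphism, and so is $M^-\to X_2^\sharp$. By (2.1),

$$H_*(X_2,M_2^+;\mathbb Z)=0=H_*(X_2,M_2^-;\mathbb Z).\tag{3.2}$$

### Step 2: fundamental groups

Put $G_1=\pi_1M_1$ and $\Gamma_1=\pi_1X_1$. Let $G_2$ and $\Gamma_2$ be the quotients of $\pi_1M_2$ and $\pi_1X_2$ obtained by killing all loops in $P$ and in $0\times P$ respectively. These loops are trivial in $M_1$ and in $X_1$. So van Kampen's theorem and (2.2) give
$$\pi_1M=G_1*G_2*\Phi,\qquad \pi_1X=\Gamma_1*\Gamma_2*\Phi,$$
where $\Phi$ is free of rank $|\pi_0P|-1$.

Use the same connecting paths, in $M^0$, for both decompositions. Then $j^0_*$ is the free product of $(j_1^-)_*$, a map $G_2\to\Gamma_2$, and $\mathrm{id}_\Phi$. By (3.1) each of these is onto. In particular $\operatorname{rk}\Gamma_i\le\operatorname{rk}G_i$ for $i=1,2$.

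The map $j^+$ sends $M_1$ into $X_1$. Apply Lemma 3.1 to $j^+_*$, with a base point in $M_1$. It shows that $(j_1^+)_*:G_1\to\Gamma_1$ is an isomorphism.

The map $j^-$ sends $M_2$ into $X_2$. Apply Lemma 3.1 to $j^-_*$, with a base point in $M_2$. It shows that $j^-_*$ carries the image of $\pi_1M_2$ onto the image of $\pi_1X_2$. Dividing by normal closures, we see that $j^-$ induces an isomorphism
$$\pi_1(M/M_2)\to\pi_1(X/X_2).$$

The maps $M/M_2\to X/X_2$ induced by $j^-$ and $j^0$ are homotopic through $I_2\times N_1$, because $I_2\times A_1\subset X_2$. Hence
$$(j_1^-)_**\mathrm{id}:G_1*\Phi\to\Gamma_1*\Phi$$
is an isomorphism, and therefore so is $(j_1^-)_*$.

### Step 3: twisted homology and torsion

Let $\rho:\pi_1X\to\Gamma_1$ be the projection, and use the local coefficient system $\Lambda=\mathbb Z\Gamma_1$ defined by $\rho$. On $X_1$ it computes the homology of the universal cover. On $X_2$ it is constant, so (3.2) gives $H_*(X_2,M_2^\pm;\Lambda)=0$. Also $H_*(X,M^\pm;\Lambda)=0$.

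The exact sequences of the triples $(X,X_2^\sharp,M^-)$ and $(X,X_1^\sharp,M^+)$, with excision and (2.1), now give
$$H_*(X_1,M_1^-;\Lambda)=0=H_*(X_1,M_1^+;\Lambda).$$
By Step 2 and Whitehead's theorem, $j_1^\pm$ are homotopy equivalences. So $M_1$ is an h-page.

Triangulate so that all the pieces are subcomplexes. We have a short exact sequence of based acyclic complexes
$$0\to C_*(X_2^\sharp,M^-;\Lambda)\to C_*(X,M^-;\Lambda)\to C_*(X_1^\sharp,M^0;\Lambda)\to0.$$
The first has the same torsion as $\Lambda\otimes_{\mathbb Z}C_*(X_2,M_2^-;\mathbb Z)$. This torsion is zero because $\mathrm{Wh}(1)=0$. Additivity of torsion [Mi, §3] gives
$$\tau(X_1,M_1^-)=\rho_*\,\tau(X,M^-)\in\mathrm{Wh}(\Gamma_1).$$

So $M_1$ is an s-page if $M$ is. For $w\ge6$, every s-page is a page by the relative s-cobordism theorem. ∎

## 4. Three lemmas on 3-manifolds

In this section and the next we work piecewise linearly. In these dimensions this is equivalent to working smoothly.

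**Lemma 4.1.** *Every compact subpolyhedron of the universal cover of a compact 3-manifold $V$ embeds in $S^3$. Hence every compact simply connected submanifold of $J\times V$ embeds in $S^4$.*

*Proof.* The manifold $V$ is a retract of its double. So $\widetilde V$ embeds in the universal cover of a closed 3-manifold, which we may take to be orientable.

By geometrization, closed orientable irreducible 3-manifolds have universal cover $S^3$ or $\mathbb R^3$; see [AFW]. By prime decomposition, the universal cover of any closed orientable 3-manifold is thus a connected sum, along a tree, of copies of $S^3$ and $\mathbb R^3$. A compact subset meets finitely many pieces and so embeds in $S^3$.

For the second assertion, lift the submanifold to $J\times\widetilde V$ and use $J\times S^3\subset S^4$. ∎

Laudenbach [La, Theorem I] proved that homotopic embedded 2-spheres in a 3-manifold are isotopic as submanifolds. His hypothesis was the Poincaré conjecture, now a theorem. The manifold may be non-orientable and may have boundary; see [MN, §3]. We need the following standard extension to systems of spheres.

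**Lemma 4.2.** *Let $S_1,\dots,S_k$ and $S_1',\dots,S_k'$ be two systems of disjoint spheres in the interior of a compact 3-manifold $Q$. Suppose that $S_i\simeq S_i'$ for each $i$, and that the classes $[S_i]\in H_2(Q;\mathbb Z/2)$ are independent. Then an ambient isotopy supported in the interior carries each $S_i$ to $S_i'$.*

*Proof.* By Laudenbach's theorem we may assume that $S_1=S_1'$. By induction it suffices to show, for $i>1$, that $S_i\simeq S_i'$ in $Q$ cut along $S_1$.

The lifts of $S_1$ cut the universal cover $\widetilde Q$ into simply connected pieces. Lifting a homotopy gives homologous spheres $\widetilde S_i$ and $\widetilde S_i'$. If a lift $\widetilde S_1$ separated them, the Mayer–Vietoris sequence would make $[\widetilde S_i]$ a multiple of $[\widetilde S_1]$. This contradicts independence, so they lie in one piece $U$.

No lift of $S_1$ bounds a compact submanifold, since $[S_1]\neq0$. Hence $H_3(\widetilde Q,U)=0$, and $H_2(U)\to H_2(\widetilde Q)$ is injective. By the Hurewicz theorem the two spheres are homotopic in $U$. ∎

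The next proof uses the method of Stallings' proof of Kneser's conjecture [He, Chapter 7]; compare also [HL]. Call a surface in $V$ *null* if all its loops are null-homotopic in $V$.

**Lemma 4.3.** *Let $V$ be a compact connected 3-manifold, and let $g:V\to V$ be a homotopy equivalence equal to the identity on $\partial V$. Let $B_1,\dots,B_k$ be disjoint, properly embedded, connected, two-sided null surfaces with nonempty boundary.*

*Then there are disjoint, properly embedded, connected, planar null surfaces $F_i$ with $\partial F_i=\partial B_i$ and the following property. For suitably oriented lifts to $\widetilde V$, the chain $\widetilde g(\widetilde F_i)-\widetilde B_i$ is a null-homologous cycle.*

*Proof.* Homotope $g$ relative to $\partial V$ so that $g^{-1}(\partial V)=\partial V$ and $g$ is transverse to $B=\bigcup B_i$. Put $F=g^{-1}(B)$.

Let $\mathcal T$ be the tree dual to the preimage of $B$ in $\widetilde V$. Each edge $e$ corresponds to a lift $\widetilde B_e$ of some $B_i$, and the deck group acts freely on the edges. The preimage $\widetilde F$ of $F$ is the disjoint union of the surfaces $\widetilde F_e=\widetilde g^{-1}(\widetilde B_e)$. These have three properties.

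1. Each $\widetilde F_e$ is compact and projects injectively to $V$. This holds because $g_*$ is an isomorphism.
2. The complementary regions of $\widetilde F$ are labelled, equivariantly with respect to $g_*$, by vertices of $\mathcal T$. The two sides of any component of $\widetilde F_e$ carry the two endpoints of $e$.
3. With $\widetilde F_e$ oriented by this labelling and $\widetilde B_e$ suitably oriented, $\widetilde g(\widetilde F_e)-\widetilde B_e$ is a null-homologous cycle. Indeed, $\widetilde F_e\to\widetilde B_e$ is a homeomorphism on boundaries and so has degree $\pm1$.

We modify $F$ by compressions and tubings in the interior of $V$. In $\widetilde V$, each move relabels an equivariant family of balls, each from one endpoint of an edge $e$ to the other. It changes $\widetilde F_e$ by the boundary of such a ball. So properties 1–3 persist.

By property 1, $F$ is null. By the loop theorem we can therefore compress $F$ until all its components are discs and spheres.

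Suppose now that some $\widetilde F_e$ is disconnected. The labelling maps the dual tree of $\widetilde F$ to $\mathcal T$, sending edges to edges, and this map is not injective. A locally injective map of trees is injective. So some region is adjacent to two distinct components of a single $\widetilde F_{e'}$.

By property 1, these two components project to distinct components of $F$. Join them by an arc in that region whose projection is embedded, and tube $F$ along the projected arc. This reduces the number of components of $F$ and keeps every component planar. After finitely many steps every $\widetilde F_e$ is connected. ∎

## 5. Proof of Theorem B

If $M_1\subset W_1\#\Sigma$ is a page, then it is a Murasugi sum of $M_1\subset W_1$ with a 3-ball in $\Sigma$. This proves one direction.

Conversely, let $P$ be a 3-ball and let $M$ be a page. Fix a product structure $\Theta:X\to J\times M$ equal to the identity on $M^+\cup(J\times\partial M)$. By Theorem A, $X_1$ is an h-cobordism.

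First suppose that $A_2=\partial P$. Then $M_1=P$, so $X_1$ is contractible with boundary $S^3$. By Lemma 4.1 it embeds in $S^4$. Let $\Sigma$ be its closed complement capped with a ball. Then $\Sigma$ is invertible and $X_1\#\Sigma$ is a 4-ball, as required.

From now on assume that $A_2\ne\partial P$. We will embed $X_1$ as a boundary connected summand of $J\times Q$, where $Q$ is $M_1$ with some 2-handles attached. We will then cancel those handles by 3-handles attached away from $X_1$.

### Step 1: the manifold $Q$

The circles of $\partial A_2$ cut the sphere $\partial P$ into planar regions. We use the letter $a$ for regions in $A_2$ and the letter $b$ for the others. The regions and circles are the vertices and edges of a tree, in which the two types of vertex alternate. Root this tree at a region $b_0$.

For each $a$, take a 3-ball $C_a$ whose boundary is a copy of $\partial P$, and glue it to $M_1$ along $a\subset\partial M_1$. Put
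$$Q=M_1\cup\bigcup_aC_a,\qquad \partial_0=M_1\cap\partial M=\partial M_1\setminus\operatorname{int}A_2 .$$

The boundary of $Q$ consists of $\partial_0$ and one disc, called a *cap*, for each circle of $\partial A_2$. If $F\subset M_1$ is a surface with the same boundary as a region $b$, let $\widehat F$ be its union with the corresponding caps. In particular, $\widehat b$ is a sphere.

Let $M^*\to M$ be the cover corresponding to $\pi_1M_1\le\pi_1M=\pi_1M_1*\pi_1M_2$. Identify $M_1$ with its preferred lift, so that $\pi_1M_1\to\pi_1M^*$ is an isomorphism.

**Claim.** *Every compact subpolyhedron $L$ with $M_1\subset L\subset M^*$ has an embedding in $Q$ which is the identity on $M_1$.*

*Proof.* Since $\pi_1M_1\to\pi_1M^*$ is onto, each component of $\overline{M^*\setminus M_1}$ meets $M_1$ in a single region $a$. Call this component $U_a$.

By van Kampen's theorem, $\pi_1M^*$ is the free product of $\pi_1M_1$ and the groups $\pi_1(P\cup U_a)$. So each $P\cup U_a$ is simply connected and lifts to $\widetilde M$.

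By Lemma 4.1, $P\cup(L\cap U_a)$ embeds in $S^3$. The closed complement of $P$ in $S^3$ is a ball by Alexander's theorem. Identify it with $C_a$ relative to the boundary. This embeds $L\cap U_a$ in $C_a$, extending the identity on $a$. These embeddings and the identity of $M_1$ together embed $L$ in $Q$. ∎

### Step 2: embedding $X_1$ in $J\times Q$

Put $Y=X_1\cup(I_2\times N_1)\subset X$. This is $X_1$ with a collar added along part of $M_1^-$, so $(Y,M_1^+)\cong(X_1,M_1^+)$. The frontier of $Y$ in $X$ is the properly embedded 3-ball
$$\Delta=(I_2\times A_1)\cup(0\times P)\cup(I_1\times A_2).$$

Since $M_1^+\to Y$ is a homotopy equivalence, $\Theta|_Y$ lifts to an embedding $Y\to J\times M^*$ which is the identity on $M_1^+=1\times M_1$. Apply the Claim to a compact neighbourhood $L$ of the projection of its image. We obtain an embedding
$$\varepsilon:Y\to T:=J\times Q .$$

Each point of $Y\cap(J\times\partial M)$ lies in $J\times\partial_0$ and is joined to $M_1^+$ by a vertical segment in $Y$. So $\varepsilon$ is the identity on this set, and maps it into $J\times\partial Q$. Also $\varepsilon$ maps $Y\cap M^\pm$ into $\{\pm1\}\times Q$. By invariance of domain, it maps $Y\cap\operatorname{int}X$ into $\operatorname{int}T$.

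Thus $\varepsilon^{-1}(\partial T)=\partial Y\setminus\operatorname{int}\Delta$. Identifying $Y$ with its image, we get a boundary connected sum
$$T=Y\cup_\Delta Z .$$

### Step 3: spheres in $\partial Z$

At level $-1$, the map $\varepsilon$ gives an embedding $\psi:N_1\to Q$. It is the identity on $N_1\cap\partial_0$, and it sends the rest of $N_1$ into $\operatorname{int}Q$. Put $R=\overline{Q\setminus\psi(N_1)}$. Then
$$\{-1\}\times\operatorname{int}R\subset\partial Z\setminus\Delta .$$

The boundary of $R$ consists of disjoint spheres $S_b$, one for each region $b$. The sphere $S_b$ is obtained from $\widehat b$ by replacing $b\cap A_1$ with $\psi(b\cap A_1)$.

We now find the homotopy classes of these spheres. Choose a map $r_1:X_1\to M_1$ with $r_1j_1^+=\mathrm{id}$ which is the projection on $I_1\times\partial M_1$. Then $h=r_1j_1^-$ is a self-homotopy equivalence of $M_1$, equal to the identity on $\partial M_1$. Extend it by the identity to $Q$.

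Let $p:T\to Q$ be the projection. The maps $p\varepsilon$ and $r_1$ from $X_1$ to $Q$ agree on $M_1^+\cup(I_1\times\partial_0)$. This subspace is a strong deformation retract of $X_1$, so the maps are homotopic relative to it. Hence $p\varepsilon j_1^-\simeq h$ relative to $\partial_0$.

The restriction of $p\varepsilon$ to $I_2\times A_1$ is a homotopy, relative to $\partial A_1$, from $\psi|_{A_1}$ to $p\varepsilon j_1^-|_{A_1}$. Since $\partial A_1\subset\partial_0$, we get $\psi|_{A_1}\simeq h|_{A_1}$ relative to $\partial A_1$. The map $h$ is the identity on $\widehat b\setminus A_1$. Therefore

$$S_b\simeq h(\widehat b)\quad\text{in }Q.\tag{5.1}$$

### Step 4: homotopic spheres in standard position

Let $g$ be a homotopy inverse of $h|_{M_1}$ relative to $\partial M_1$, and extend it by the identity to $Q$.

For each $b\ne b_0$, push the interior of $b$ into the interior of $P$. This gives disjoint, properly embedded, two-sided null surfaces $B_b\subset M_1$. Lemma 4.3 provides disjoint connected planar surfaces $F_b\subset M_1$ with $\partial F_b=\partial b$. Put $S_b'=\widehat{F_b}$.

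By Lemma 4.3, the spheres $g(S_b')$ and $\widehat{B_b}$ have homologous lifts to $\widetilde Q$. By the Hurewicz theorem they are homotopic. Since $\widehat{B_b}\simeq\widehat b$, applying $h$ and using (5.1) gives

$$S_b'\simeq S_b\qquad(b\neq b_0).\tag{5.2}$$

### Step 5: cancelling handles

Write $C_a=D^2\times[0,1]$ as follows. The cap for the circle between $a$ and its parent is $D^2\times1$. The caps for the children $b$ of $a$ are $d_b\times0$, where the $d_b$ are disjoint discs in $\operatorname{int}D^2$.

Choose smaller discs $d_b'\subset\operatorname{int}d_b$. Removing the cylinders $d_b'\times[0,1]$ from $Q$ leaves a manifold $M_1'$, which is $M_1$ with a collar added along $A_2$. So $Q$ is $M_1'$ with one 2-handle $d'_b\times[0,1]$ for each $b\ne b_0$. Let $\alpha_b$ be the cocore arc of this handle.

Accordingly, $T$ is $J\times M_1'$ with one 4-dimensional 2-handle $H_b$ for each $b\neq b_0$. The handle $H_b$ misses $M_1^+$, and its belt circle is $\partial(J\times\alpha_b)$. The pair $(J\times M_1',M_1^+)$ is a product.

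Push the spheres $S_b'$ slightly into $\operatorname{int}Q$, moving vertically in the handles. Then $S'_b$ runs exactly once over the handle indexed by $b$. Otherwise it meets only handles indexed by grandchildren of $b$.

Attach 3-handles to $T$ along the spheres $\{-1\}\times S_b'$. Order the indices by decreasing distance from $b_0$, and attach the handles in pairs: first $H_b$, then the 3-handle along $S_b'$. This is possible because $S_b'$ misses all later 2-handles.

In each pair, the attaching sphere meets the belt circle transversely in one point. So each pair cancels [RS, Chapter 6], and it does so away from $M_1^+$. The resulting manifold, paired with $M_1^+$, is therefore a product.

The matrix of mod 2 intersection numbers between the spheres $S'_b$ and the arcs $\alpha_{b'}$ is triangular, with ones on the diagonal. So the classes $[S_b']\in H_2(Q;\mathbb Z/2)$ are independent.

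Push each $S_b$ into $\operatorname{int}R$. By (5.2) and Lemma 4.2, the systems $\{S_b\}_{b\ne b_0}$ and $\{S_b'\}_{b\ne b_0}$ are ambient isotopic in $\operatorname{int}Q$.

Let $T'$ be $T$ with 3-handles attached along the spheres $\{-1\}\times S_b$, $b\ne b_0$. It follows that $(T',M_1^+)$ is also a product. These handles are attached to $\partial Z\setminus\Delta$, so
$$T'=Y\cup_\Delta Z'$$
for a compact 4-manifold $Z'$.

### Step 6: identifying $Z'$

The inclusions of $M_1^+$ into $Y$ and into $T'$ are homotopy equivalences. Hence so is $Y\to T'$, and $Z'\simeq T'/Y$ is contractible.

We have $\partial T'=\partial Y\,\#\,\partial Z'$, and both $\partial T'$ and $\partial Y$ are homeomorphic to the double of $M_1$. By Grushko's theorem $\partial Z'$ is simply connected, so it is $S^3$.

Thus $\Sigma=Z'\cup D^4$ is a homotopy sphere. It is invertible by Lemma 4.1, because $Z'\subset T'\cong J\times M_1$. Finally,
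$$(X_1\#\Sigma,\,M_1^+)\cong(Y\cup_\Delta Z',\,M_1^+)=(T',M_1^+)$$
is a product. So $M_1\subset W_1\#\Sigma$ is a page. Reversing coorientations gives the same conclusion for $M_2$.

### The two consequences

By Freedman's theorem [FQ], $\Sigma$ is homeomorphic to $S^4$. So $X_1$ is homeomorphic, relative to its boundary, to the product $X_1\#\Sigma$. This proves (1).

If the Schoenflies conjecture holds, then $\Sigma\cong S^4$, so $M_1\subset W_1$ is a page.

Conversely, let a smooth 3-sphere cut $S^4$ into $X_1$ and $X_2$. Regard these as cobordisms with base $M_1=M_2=P=D^3$, with $M_1^-=M_2^+$ a ball in their common boundary. Their composition is $S^4$ cut along the complementary 3-ball, which is a 4-ball. So the Murasugi sum is a page. If its summands are pages, then $X_1$ and $X_2$ are 4-balls. This proves (2). ∎

## 6. Proof of Theorem C

Summands of pages are s-pages by Theorem A.

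For the converse we use Quinn's stable s-cobordism theorem [Qu, Theorem 1.1]. It states that a compact smooth 5-dimensional s-cobordism, with a given product structure on its side boundary, becomes a product relative to that structure after connected sum with $I\times\#^k(S^2\times S^2)$ along an arc joining its ends, for some $k$. All such arcs are isotopic, so we may use one parallel to the side boundary.

Let $M_1$ be an s-page, and take $k$ as above for $X_1$. Let $M_2$ be $\#^k(S^2\times S^2)$ minus an open ball, embedded so that $X_2$ is a product. Sum along a ball so that $M$ is the boundary connected sum of $M_1$ and $M_2$. Then $X\cong X_1^\sharp$ is Quinn's stabilization of $X_1$. So $M$ is a page.

It remains to find an s-page that is not a page. Let $K$ be the K3 surface. Every isometry of the intersection form of a closed simply connected smooth 4-manifold is induced by a smooth h-cobordism [Kr]. Choose an h-cobordism from $K$ to $K$ inducing $-1$ on $H_2(K)$.

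Remove a tubular neighbourhood of an arc joining its ends. The result is the splitting $X_1$ of an s-page $M_1\cong K\setminus\operatorname{int}D^4$. If $M_1$ were a page, restoring the tube would give a diffeomorphism of $K$ inducing $-1$ on $H_2(K)$. Donaldson [Do] proved that no such diffeomorphism exists. ∎

## 7. Proof of Theorem D

Put $n=w-1\ge3$. Let $\gamma$ be the given loop, pushed into the interior of $P\cap\partial M_1$. It has a tubular neighbourhood $A_2=S^1\times D^{n-2}$ there. Attach a 2-handle $N_2=D^2\times D^{n-2}$ along $A_2$, and put $M_2=P\cup N_2$. Take $X_2$ to be a product, so that $M_2$ is a page.

Write $I_1\times N_2=D^2\times D^{n-1}$. Tie a local knot in the disc $0\times D^{n-1}$, using an iterated spin of the trefoil. The knotted disc has a trivialized tubular neighbourhood $\nu\cong D^2\times D^{n-1}$ which is standard near the boundary. Let $E$ be the closed complement of $\nu$, and put
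$$X_1=(I_1\times M_1)\cup_{I_1\times A_2}E .$$

After absorbing a collar of $A_2$, the boundary of $X_1$ is identified with $\partial(I_1\times M_1)$. This defines a Seifert hypersurface $M_1\subset W_1$. Forming $X_1^\sharp$ glues $\nu$ back in, so $X_1^\sharp\cong I_1\times M$. Hence the sum is a page.

Let $\pi=\pi_1E$ be the trefoil group and $\mu$ a meridian. Let $m\neq1$ be the order of $\gamma$ in $\pi_1M_1$, with $m=0$ if the order is infinite. By van Kampen's theorem,
$$\pi_1X_1=\pi_1M_1*_{\mathbb Z/m}\big(\pi/\langle\!\langle\mu^m\rangle\!\rangle\big),$$
where $\gamma$ is identified with $\mu$. The second factor maps to $SL_2(\mathbb Z/m)$ by sending the two standard meridian generators to
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-1&1\end{pmatrix}.$$

These matrices do not commute, and each generates a copy of $\mathbb Z/m$. So the amalgamated subgroup embeds as a proper subgroup of the second factor. Therefore $\pi_1M_1\to\pi_1X_1$ is not onto, and $M_1$ is not an h-page. ∎

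## References

[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, European Mathematical Society, 2015.

[Do] S. K. Donaldson, Polynomial invariants for smooth four-manifolds, *Topology* 29 (1990), 257–315.

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[Ga] D. Gabai, The Murasugi sum is a natural geometric operation, *Contemp. Math.* 20 (1983), 131–143; II, *Contemp. Math.* 44 (1985), 93–100.

[He] J. Hempel, *3-Manifolds*, Annals of Mathematics Studies 86, 1976.

[HL] H. Hendriks, F. Laudenbach, Scindement d'une équivalence d'homotopie en dimension 3, *Ann. Sci. École Norm. Sup.* 7 (1974), 203–217.

[KKKMN] H. Karimi, S. Kim, T. Kindred, M. Miller, P. Naylor, Spanning solids and Murasugi sum in dimension four, arXiv:2607.10018.

[Ki] T. Kindred, How natural of a geometric operation is Murasugi sum?, arXiv:2609.13093.

[Kr] M. Kreck, h-cobordisms between 1-connected 4-manifolds, *Geom. Topol.* 5 (2001), 1–6.

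[La] F. Laudenbach, Sur les 2-sphères d'une variété de dimension 3, *Ann. of Math.* 97 (1973), 57–81.

[Li] D. Lines, On odd-dimensional fibred knots obtained by plumbing and twisting, *J. London Math. Soc.* 32 (1985), 557–571.

[Mi] J. Milnor, Whitehead torsion, *Bull. Amer. Math. Soc.* 72 (1966), 358–426.

[MN] M. Miller, P. Naylor, Trisections of non-orientable 4-manifolds, arXiv:2010.07433.

[OP] B. Ozbagci, P. Popescu-Pampu, Generalized plumbings and Murasugi sums, *Arnold Math. J.* 2 (2016), 69–119.

[Qu] F. Quinn, The stable topology of 4-manifolds, *Topology Appl.* 15 (1983), 71–77.

[RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

[Sa] O. Saeki, Knotted homology 3-spheres in $S^5$, *J. Math. Soc. Japan* 40 (1988), 65–75.

[St] J. Stallings, Constructions of fibred knots and links, *Proc. Sympos. Pure Math.* 32, Part 2 (1978), 55–60.
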